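\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Oc}{\mathcal{O}}\newcommand{\Xc}{\mathcal{X}}\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Mc}{\mathcal{M}}\newcommand{\Fc}{\mathcal{F}}\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}\newcommand{\Wc}{\mathcal{W}}\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Hc}{\mathcal{H}}\newcommand{\Dc}{\mathcal{D}}\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}\newcommand{\Af}{\mathfrak{A}}\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\gf}{\mathfrak{g}}\newcommand{\nf}{\mathfrak{n}}\newcommand{\mf}{\mathfrak{m}}
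\newcommand{\zf}{\mathfrak{z}}\newcommand{\F}{\mathbb{F}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}\newcommand{\GG}{\mathbb{G}}
\newcommand{\bM}{\mathbf{M}}\newcommand{\bL}{\mathbf{L}}\newcommand{\bX}{\mathbf{X}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spr}{Spr}\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Fil}{Fil}

\title{Patched modules over Steinberg deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a definite unitary group of rank $n$ that is ramified at division algebras, and let $\bar\rho$ be a mod $l$ Galois representation that is automorphic for $G$ and scalar at the ramified places. Under Taylor--Wiles and large image hypotheses, and when the ramified places have a common residue characteristic, we identify the patched module of $G$ with an explicit divisorial sheaf on the Steinberg component. We deduce that, for $l$ outside a finite set depending only on $n$, a place of invariant $m/n$ multiplies the multiplicity of $\bar\rho$ by $\frac1n\binom nm^2$. This extends the multiplicity two phenomenon of Ribet and Manning to all ranks and all invariants.
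\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $n\ge2$, a prime $l>n$, and a sufficiently large finite extension $E/\Q_l$ with integers $\Oc$, uniformiser $\varpi$ and residue field $\F$. For a prime power $q\equiv1\bmod l$, the \emph{Steinberg component} $\Xc$ of the moduli space of Langlands parameters is the closure in $(GL_n\times\mathfrak{gl}_n)_\Oc$ of
\[\{(\Phi,N)\text{ over }\bar E:\Phi N=qN\Phi,\ N\text{ regular nilpotent}\}.\]
Applying the Taylor--Wiles--Kisin method to a group ramified at a division algebra produces a maximal Cohen--Macaulay module over a completion of $\Xc$. Its number of generators is the multiplicity of a Galois representation in a space of mod $l$ automorphic forms.

For $n=2$, Ribet \cite{Rib} discovered that this multiplicity can be two. Manning \cite{Man21} determined the patched module from its self-duality and deduced a multiplicity $2^k$ theorem; he later treated certain groups of rank four built from quaternion algebras \cite{Man24}. Funck and Shotton \cite[Section 6]{FS} took up the case $n=3$. They found three candidates for the patched module, with $3$, $3$ and $16$ generators, and pointed out that the self-duality needed for Manning's argument is not available globally. In this article we determine the patched module, and the multiplicity, for division algebras of every degree and every invariant.

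Let $F/F^+$ be a CM extension, unramified at all finite places. Let $p\ne l$ be an odd prime, unramified in $F$, such that the places of $F^+$ above $p$ split in $F$. Let $S$ be a non-empty set of these places. For $v\in S$ choose a place $\tilde v\mid v$ of $F$, with residue field of order $q_v$, and an embedding $\tau_v:F\to\bar\Q$ that induces $\tilde v$ under a fixed map $\bar\Q\to\bar\Q_p$.

Let $G/F^+$ be a unitary group of rank $n$ as in \cite[Section 3.3]{CHT}. It is compact at infinity and quasi-split at the finite places outside $S$. For $v\in S$ we have $G(F_v^+)=D_v^\times$, where $D_v$ is a division algebra of invariant $m_v/n$ with $0<m_v<n$. Let $U$ be the level that is $\Oc_{D_v}^\times$ at $v\in S$ and hyperspecial elsewhere, and let $\Ac(U,\F)$ be the space of $\F$-valued functions on $G(F^+)\backslash G(\mathbb A^\infty_{F^+})/U$. Let $\mf$ be a maximal ideal of the Hecke algebra at the split places prime to $pl$. We suppose that $\mf$ occurs in $\Ac(U,\F)$ and write $\bar\rho:G_F\to GL_n(\F)$ for its Galois representation.

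\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item The prime $l\ge2(n+1)$ is unramified in $F$, and the places of $F^+$ above it split in $F$.
\item The representation $\bar\rho|_{G_{F(\zeta_l)}}$ is absolutely irreducible, the image of $G_{F^+(\zeta_l)}$ is big in the sense of \cite{CHT}, and $\bar\rho$ is decomposed generic in the sense of \cite{CS}.
\item If $F'$ is the Galois closure of $F$, then $\bigotimes_{v\in S}\Lambda^{m_v}\bar\rho^{\,\tau_v}$ is an absolutely irreducible representation of $G_{F'}$.
\item For $v\in S$, we have $q_v\equiv1\bmod l$, and $\bar\rho$ is unramified at $\tilde v$ with scalar Frobenius.
\end{enumerate}
\end{assumption}

Condition (4) describes the most singular point of $\Xc$; for $n=2$ it is the case in which multiplicity two occurs. If $|S|=1$ then (3) holds whenever $\bar\rho(G_{F'})\supset SL_n(\F_l)$. Our main result is the following.

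\begin{theorem}\label{thm:main}
There is a finite set of primes $\Sigma_n$, depending only on $n$, such that if Assumption~\ref{ass} holds and $l\notin\Sigma_n$ then
\[\dim_\F\Ac(U,\F)[\mf]=\prod_{v\in S}\frac1n\binom n{m_v}^2.\]
\end{theorem}

The local factor is $\binom nm$ times the rational Catalan number $\frac1n\binom nm$. It is $2$ for $n=2$ and $3$ for $n=3$. From $n=5$ onwards it depends on the division algebra: it is $5$ or $20$ for $n=5$, and $7$, $63$ or $175$ for $n=7$.

In Section~\ref{sec:steinberg} we define a divisorial sheaf $\Af_m$ on $\Xc$ from the lattice path that runs just above the line of slope $m/n$. The patched module $M_\infty$ of $G$ is a module over a power series ring $R^{\mathrm{St}}_\infty$ over the completed local ring of $\prod_{v\in S}\Xc_v$ at $\bar\rho$, and its fibre at the closed point is dual to $\Ac(U,\F)[\mf]$. Theorem~\ref{thm:main} therefore follows from the next two theorems. The first excludes no further primes.

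\begin{theorem}\label{thm:patched}
Under Assumption~\ref{ass}, $M_\infty$ is isomorphic to the pullback of $\boxtimes_{v\in S}\Af_{m_v}$ to $R_\infty^{\mathrm{St}}$.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $l\notin\Sigma_n$ and let $0<m<n$ be coprime to $n$. At the point $(\Phi,N)=(1,0)$ of the special fibre, $\Af_m$ is maximal Cohen--Macaulay and has exactly $\frac1n\binom nm^2$ minimal generators.
\end{theorem}

The opposite normalisation of invariants, or of $\bar\rho$, exchanges $m_v$ and $n-m_v$ in Theorem~\ref{thm:patched}. For $n=3$ the sheaves $\Af_1$ and $\Af_2$ give the candidates $\nu(L_1)$ and $\nu(-L_3)$ of \cite{FS}, so the third candidate does not occur. In general Theorem~\ref{thm:patched} shows that the patched module is purely local, as predicted by the conjectures of Zhu \cite{Zhu20}. The set $\Sigma_n$ is defined by an explicit complex over $\Z$, but we do not compute it. We also do not treat sets $S$ of mixed residue characteristics.

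To prove Theorem~\ref{thm:patched} we realise the Shimura set of $G$ in the special fibre of a Shimura variety of signature $(m_v,n-m_v)$. The group of that variety is split at $S$, and its cohomology \emph{is} self-dual. We compare the two patched modules by means of Zhu's categorical local Langlands correspondence \cite{Zhu25} and the local-global compatibility theorem of Yang and Zhu \cite{YZ}. We need these only after inverting $l$, since a divisorial sheaf on $\Xc$ is determined by its generic fibre. Yang \cite{Yan} used the same results to prove Ihara's lemma for banal $l$, and Sempliner and Yang \cite{SY} have applied the correspondence to the Cohen--Macaulay property of commuting schemes. We neither use nor prove that $\Xc$ is Cohen--Macaulay.

For Theorem~\ref{thm:local}, we specialise $\Af_m$ to the associated graded of the cuspidal $D$-module on $\mathfrak{sl}_n$, using a formula of Ma \cite{Ma}. We then show that this associated graded is generated by its minuscule isotypic component. The proof uses the harmonic metrics on representations of Cherednik algebras that were recently introduced by Griffeth \cite{Gri1,Gri2}.

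The article is arranged as follows. Section~\ref{sec:steinberg} contains the geometry of $\Xc$ that we need. In Section~\ref{sec:koszul} we reduce Theorem~\ref{thm:local} to a statement about the cuspidal $D$-module, which we prove in Section~\ref{sec:cuspidal}. In Section~\ref{sec:cllc} we compute the coherent sheaf attached to a division algebra in characteristic zero, and in Section~\ref{sec:patching} we prove Theorem~\ref{thm:patched}.

\section{The Steinberg component}\label{sec:steinberg}

\subsection{The sheaves $\Af_m$}
Let $V$ be the standard representation of $GL_n$, let $T$ be the diagonal torus, and let $L_1,\dots,L_n$ be the weights of $V$. Put $\alpha_i=L_i-L_{i+1}$ and $\theta=\sum_i\alpha_i$. A flag $V=\Fc_0\supset\dots\supset\Fc_n=0$ over a scheme defines line bundles $\Oc(\nu)$, with $\Oc(L_i)=\Fc_{i-1}/\Fc_i$. We write $\nf$ for the bundle of endomorphisms $N$ with $N\Fc_{i-1}\subset\Fc_i$. Such an $N$ induces maps $y_i:\Oc(\nu+\alpha_i)\to\Oc(\nu)$. For $\beta=\sum a_i\alpha_i$ with $a_i\ge0$ we put $y^\beta=\prod y_i^{a_i}$.

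On $\Xc_E$ the eigenvalues of $\Phi$ are $t,qt,\dots,q^{n-1}t$. The eigenlines give a split flag and an isomorphism $\Xc_E\cong GL_n\times^T(\GG_m\times\mathbb A^{n-1})$, with coordinates $t,y_1,\dots,y_{n-1}$ on the fibre. Let $\Yc_i$ be the divisor $y_i=0$ and $\Yc=\sum\Yc_i$. Then
\begin{equation}\label{eq:divisors}
\Oc(\nu)(\Yc_i)\cong\Oc(\nu-\alpha_i),\qquad\omega_{\Xc_E}\cong\Oc(-\Yc).
\end{equation}

The reduced special fibre of $\Xc$ is $\GG_m\times C$, where $C$ is the variety of pairs of commuting nilpotent matrices. By \cite{Bar}, $C$ is geometrically irreducible of dimension $n^2-1$. Let $j:\Uc\to\Xc$ be the open set where $l$ is invertible or $N$ is regular. It is smooth over $\Oc$, its complement has codimension at least two, and the flag extends over it by $\Fc_i=\ker N^{n-i}$.

For $0<m<n$ coprime to $n$, define
\[\lambda=\lambda_m=\sum_{i=1}^n\Bigl(\Bigl\lceil\frac{im}n\Bigr\rceil-\Bigl\lceil\frac{(i-1)m}n\Bigr\rceil\Bigr)L_i,\qquad\Af_m=j_*\Oc(\lambda_m).\]
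Replacing ceilings by floors gives $\lambda-\theta$. Both $\lambda$ and $\lambda-\theta$ are weights of $\Lambda^mV$.

We use the same notation for a finite product of copies of $\Xc$, with $q$ and $m$ depending on the factor. The index $i$ then runs over the simple roots of all the factors, and $j_*\Oc(\lambda)=\boxtimes\Af_m$.

\begin{lemma}\label{lem:pic}
Let $R$ be a power series ring over the completed local ring of such a product, at a closed point where $\Phi$ is scalar and $N=0$. Let $\Sc=\Spec R[1/l]$.
\begin{enumerate}
\item The scheme $\Sc$ is regular and connected. A maximal Cohen--Macaulay $R$-module $M$ with $M[1/l]\cong\Oc(\lambda)$ is isomorphic to the pullback of $j_*\Oc(\lambda)$.
\item The group $\Pic(\Sc)$ has no torsion of order prime to $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $(R/\varpi)^{\mathrm{red}}$ is the completion of a graded domain, so it is a domain. Hence the pullback $\Uc_R$ of $\Uc$ is regular, with integral special fibre cut out by $\varpi$. Every component of $\Spec R$ meets this fibre, so $\Sc$ is connected, and $\Pic(\Uc_R)=\Pic(\Sc)$. Thus $M$ restricts to $\Oc(\lambda)$ on $\Uc_R$. It has depth at least two along the complement, and $j_*$ commutes with flat base change.

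(2) A class killed by an integer $k$ prime to $l$ comes from a $\mu_k$-torsor $\mathcal P$. Let $\Sc^{\mathrm{an}}$ be the rigid generic fibre of $R$ and $\mathbb B$ the closed unit disc. The rule $(s,\Phi,N)\mapsto(\Phi,sN)$ defines a map $\mathbb B\times\Sc^{\mathrm{an}}\to\Sc^{\mathrm{an}}$. We have $H^1(\mathbb B\times\Sc^{\mathrm{an}},\mu_k)=H^1(\Sc^{\mathrm{an}},\mu_k)$ by \cite[Section 7.4]{Ber}, so the pullbacks of $\mathcal P$ at $s=0$ and $s=1$ are isomorphic. The isomorphism is algebraic, because a finite \'etale cover of $\Sc$ has the same connected components as its analytification \cite[Section 7.3]{dJ}. So $\mathcal P$ is pulled back from the locus $\Sc_0$ where $N=0$.

Over the closure of $\Sc_0$ in $\Spec R$, let $\tilde\Sc_0$ classify flags on whose graded pieces $\Phi$ acts by $t,qt,\dots,q^{n-1}t$. This is a projective morphism, and an isomorphism on generic fibres. Pairs consisting of $\Phi$ and such a flag form a smooth $\Oc$-scheme, so $\tilde\Sc_0$ and its special fibre are regular. The closed fibre is a product of flag varieties, so the special fibre is connected. Thus $\Pic(\Sc_0)=\Pic(\tilde\Sc_0)$. By proper base change every $\mu_k$-torsor on $\tilde\Sc_0$ comes from $\Spec\Oc$, and so this group has no $k$-torsion.
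\end{proof}

\subsection{A neighbourhood of the generic fibre}
Let $\Mc$ be the $E$-scheme of all pairs $(\Phi,N)$ with $\Phi$ invertible and $\Phi N=qN\Phi$. It is reduced, and its irreducible components are indexed by the generic Jordan type of $N$. Let $Z=E[GL_n]^{GL_n}$, mapping to $\Oc(\Mc)$ through $\Phi$. Let $\zf\subset Z$ be the ideal of the classes with eigenvalues $t,qt,\dots,q^{n-1}t$. Then $\zf$ cuts out $\Xc_E$ in $\Mc$.

Let $\Wc_B$ be the scheme of triples $(\Phi,N,\Fc)$ such that $\Phi\in GL_n$ preserves $\Fc$ and $N\in\nf$. On it, $\Phi N-qN\Phi$ is a section of $\nf$. Define $\Spr(\nu)$ to be the derived pushforward, forgetting $\Fc$, of the Koszul complex of this section tensored with $\Oc(\nu)$. The \emph{coherent Springer sheaf} is $\Spr=\Spr(0)$.

Over the $\zf$-adic completion $\hat Z$ of $Z$, the eigenvalues $t_1,\dots,t_n$ of $\Phi$ are distinct and ordered. We have $\hat Z=E[t_1^{\pm1}][[z_1,\dots,z_{n-1}]]$, where $z_i=t_{i+1}/(qt_i)-1$. Put
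\[A=\hat Z[y_1,\dots,y_{n-1}]/(y_1z_1,\dots,y_{n-1}z_{n-1}),\qquad A_I=A/(y_i:i\in I).\]

\begin{lemma}\label{lem:nodes}
After base change to $\hat Z$ we have $[\Mc/GL_n]=[\Spec A/T]$ and
\[\Spr(\nu)=\bigoplus_{w\in\Sf_n}A_{I(w)}(w\nu).\]
Every subset of $\{1,\dots,n-1\}$ occurs as some $I(w)$, and $I(w)=\emptyset$ only for $w=1$. The $\hat Z$-module $\Hom_T(A_I,A_J)$ is free, generated by $\prod_{i\in I\setminus J}z_i$.
\end{lemma}

\begin{proof}
Diagonalise $\Phi$. The element $t_j-qt_i$ is a unit unless $j=i+1$, so the only entries of $N$ that survive are the $y_i$, subject to $y_iz_i=0$. The flags preserved by $\Phi$ are indexed by $w\in\Sf_n$. For each of them, the condition $N\in\nf$ sets $y_i=0$ for $i$ in a descent set $I(w)$, and the remaining equations form a regular sequence. Finally, $A_J^T=\hat Z$, and an element of it is killed by $y_i$, for $i\notin J$, exactly when it is divisible by $z_i$.
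\end{proof}

\begin{lemma}\label{lem:sandwich}
Let $\mathcal G$ be a torsion-free sheaf of rank one on $\Xc_E$, or on a localisation of it. Suppose that there are maps $A(\lambda)\to\mathcal G\to A(\lambda-\theta)$ whose composite is a unit times $y^\theta$. Then $\mathcal G\cong\Oc(\lambda)$.
\end{lemma}

\begin{proof}
The second map is non-zero and hence injective. Its image contains $y^\theta A$ and is killed by $\zf$. But the annihilator of $\zf$ in $A(\lambda-\theta)$ is $y^\theta A\cong(A/\zf)(\lambda)$.
\end{proof}

\section{Generators of $\Af_m$}\label{sec:koszul}

In this section we prove Theorem~\ref{thm:local}, assuming a result in characteristic zero whose proof takes up the next section.

\subsection{A Koszul complex}
We work over $\Z[q]$, with $q$ an indeterminate. Consider triples $(\Phi,N,\Fc)$ with $\Phi\in GL_n$, $N\in\nf$ and $\Phi\Fc_i\subset\Fc_{i-1}$ for all $i$. Then $\Phi$ induces maps $\phi_i:\Oc(L_{i+1})\to\Oc(L_i)$. Let $\Wc$ be the complete intersection where $\phi_iy_i=0$ for all $i$. On $\Wc$, the endomorphism $\Phi N-qN\Phi$ is a section of $\nf$. Let $\Kc$ be the derived pushforward to $(GL_n\times\mathfrak{gl}_n)_{\Z[q]}$ of its Koszul complex tensored with $\Oc(\lambda-\theta)$. This is a perfect complex.

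The locus in $\Wc$ where all the $\phi_i$ vanish is $\Wc_B$. Multiplication by $y^\theta$, followed by restriction to this locus, gives maps
\begin{equation}\label{eq:K}
\Spr(\lambda)\to\Kc\to\Spr(\lambda-\theta).
\end{equation}
They are isomorphisms where $N$ is regular, and their composite is $y^\theta$.

Let $\gf=\mathfrak{sl}_n(\C)$, identified with its dual by the trace form. The regular nilpotent orbit carries a unique $SL_n$-equivariant local system of rank one with the same central character as $\Lambda^mV$. Let $\bM$ be its minimal extension to $\gf$, the \emph{cuspidal $D$-module}, which we identify with its global sections. It is simple, and we write $\gr\bM$ for the associated graded of its Hodge filtration.

\begin{proposition}[Ma]\label{prop:ma}
The sheaf $\gr\bM$ is Cohen--Macaulay of generic rank one on $C\subset\gf\times\gf$. Over $\C$, the derived restriction of $\Kc$ to $q=1$ is the pullback of $\gr\bM$ along $(\Phi,N)\mapsto(N,\Phi-\frac1n\tr\Phi)$, supported on $\tr N=0$.
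\end{proposition}

\begin{proof}
This is proved in \cite[Sections 2 and 3]{Ma}; we recall the computation in order to match conventions. On the Springer resolution, the regular orbit is the complement of the normal crossings divisor $y^\theta=0$. Let $b_i\in(0,1)$ be the fractional part of $im/n$. Our local system is spanned by the multivalued section $\prod y_i^{b_i}$ of $\Oc(\lambda-\theta)$. So this bundle is its Deligne extension with residues in $(-1,0)$, and the extension across the divisor is clean.

By Saito's strictness theorem and Laumon's formula, $\gr\bM$ is the derived pushforward of the Koszul complex of the logarithmic tangent bundle, tensored with $\Oc(\lambda-\theta)$. That bundle has a filtration with graded pieces $[\nf,\nf]$, $\mathfrak b/\nf$ and $\gf/\mathfrak b$. On a covector $\Phi$ these impose, in turn, the conditions $\Phi\Fc_i\subset\Fc_{i-1}$, $\phi_iy_i=0$ and $[\Phi,N]=0$. The Cohen--Macaulay property is due to Saito, and the support is $C$ because $\bM$ is cuspidal.
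\end{proof}

\begin{theorem}\label{thm:generators}
The fibre of $\gr\bM$ at the origin is a direct sum of $\frac1n\binom nm$ copies of $\Lambda^mV$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:local}}
The derived restriction of $\Kc$ to $(q,\Phi,N)=(1,1,0)$ is a perfect complex of $\Z$-modules. Let $\Sigma_n$ consist of the primes $l\le n$ and of those primes $l$ for which, for some $m$, either this complex has $l$-torsion in its cohomology or the support of $\Kc|_{q=1}$ has an irreducible component in characteristic $l$. This is a finite set.

Let $l\notin\Sigma_n$. Base change $\Kc$ to $\Oc$ and localise it at the closed point $(1,0)$; the ambient local ring is regular of dimension $2n^2+1$. The minimal free resolution of $\Kc$ has the same ranks as that of the complex over $\C$ at $q=1$. By Proposition~\ref{prop:ma} and Theorem~\ref{thm:generators}, it lies in degrees $[-n^2,0]$ and has rank $\frac1n\binom nm^2$ in degree zero.

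On the support of $\Kc$ we have $N$ nilpotent and $\Phi N=qN\Phi$. For fixed $N$ the solutions $\Phi$ form a torsor under its centraliser, so both fibres of the support over $\Oc$ have dimension at most $n^2$. By the acyclicity lemma, $\Kc$ is a Cohen--Macaulay module of dimension $n^2+1$.

By the choice of $\Sigma_n$, the special fibre of its support lies in $\GG_m\times C$. Every component of the support therefore contains points with $N$ regular, and so equals $\Xc$. By \eqref{eq:K}, $\Kc$ is generically a line bundle on $\Xc$. Having no embedded primes, it is a maximal Cohen--Macaulay $\Oc_\Xc$-module. Lemmas~\ref{lem:nodes} and~\ref{lem:sandwich}, applied to \eqref{eq:K}, show that $\Kc[1/l]\cong\Oc(\lambda)$. By Lemma~\ref{lem:pic}(1), $\Kc$ and $\Af_m$ have isomorphic completions, and the theorem follows.\qed

\section{The cuspidal $D$-module}\label{sec:cuspidal}

We now prove Theorem~\ref{thm:generators}. Let $J_a$ be a basis of $\gf$ consisting of Hermitian matrices and orthonormal for the trace form. Let $x_a$ and $\partial_a$ be the corresponding coordinates and derivations.

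\subsection{Cherednik algebras and metrics}
For $r>n$ with $r\equiv m\bmod n$, put
\[\bL_r=(\bM\otimes(V^*)^{\otimes r})^{SL_n},\qquad X_i=\sum_ax_aJ_a^{(i)},\qquad Y_i=\sum_a\partial_aJ_a^{(i)},\]
where the superscript indicates the tensor factor. For $i\ne j$ let $\Omega_{ij}=\sum_aJ_a^{(i)}J_a^{(j)}=(i\,j)-\frac1n$, and let $\Omega_{ii}=-\sum_{j\ne i}\Omega_{ij}$. On $\bL_r$ we have
\begin{equation}\label{eq:cherednik}
[X_i,X_j]=[Y_i,Y_j]=0,\qquad[Y_i,X_j]=\Omega_{ij},\qquad\textstyle\sum_iX_i=\sum_iY_i=0.
\end{equation}
Up to rescaling, these are the relations of the rational Cherednik algebra of $\Sf_r$ with parameter $n/r$. By \cite{BEG}, this algebra has a unique finite-dimensional simple module, and $n$ copies of that module are isomorphic to $(\C^n)^{\otimes r}$ as a representation of $\Sf_r$. By \cite{CEE} (see \cite[Section 2]{Ma}), this simple module is $\bL_r$. Schur--Weyl duality now gives
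\begin{equation}\label{eq:mult}
\dim\Hom_{SL_n}(V_\nu,\bM)=\tfrac1n\dim V_\nu
\end{equation}
for every irreducible $V_\nu$ with the central character of $\Lambda^mV$.

By a metric we mean a positive definite Hermitian form, and $\dagger$ denotes the adjoint. The next lemma is a case of a theorem of Griffeth \cite{Gri1,Gri2}; we include the short proof.

\begin{lemma}\label{lem:harmonic}
There is an $\Sf_r$-invariant metric on $\bL_r$, unique up to scalars, for which the operators $A_i=\frac12(X_i+Y_i^\dagger)$ and $B_i=\frac12(Y_i-X_i^\dagger)$ all commute.
\end{lemma}

\begin{proof}
For any invariant metric, $\Omega_{ij}=\Omega_{ji}$ is self-adjoint. Expanding and using \eqref{eq:cherednik}, we find
\[4[B_i,A_j]=[Y_i,Y_j^\dagger]+[X_j,X_i^\dagger],\quad[B_i,A_j]^\dagger=[B_j,A_i],\quad[A_i,A_j]^\dagger=[B_i,B_j].\]
Thus $\sum_i[B_i,A_i]=0$ is the moment map equation for the action of $\mathrm{Aut}_{\Sf_r}(\bL_r)$ on the tuple $(X_i,Y_i)$. As $\bL_r$ is simple, the orbit of the tuple is closed and its stabiliser is scalar. By the Kempf--Ness theorem, exactly one metric up to scalars solves the equation.

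The Jacobi identity gives
\[\tr[B_i,A_i][B_j,A_j]=\tr[B_i,A_j][B_j,A_i]+\tr[B_i,B_j][A_i,A_j].\]
Summing over $i$ and $j$ for this metric, we get $0=\sum\|[B_i,A_j]\|^2+\sum\|[A_i,A_j]\|^2$.
\end{proof}

Tensoring with a unit vector of $\Lambda^nV^*$ identifies $\bL_r$ with the image of an orthogonal projector on $\bL_{r+n}$, which commutes with $X_i$ and $Y_i$ for $i\le r$. By uniqueness, we may scale the metrics to be compatible with these inclusions. By Schur--Weyl duality, they are then induced by a single $SU(n)$-invariant metric on $\bM$.

The isotypic components of $\bM$ are finite-dimensional, so $x_a$ and $\partial_a$ have adjoints. Put
\[\sA_a=\tfrac12(x_a+\partial_a^\dagger),\qquad\sB_a=\tfrac12(\partial_a-x_a^\dagger).\]
Then $A_i=\sum\sA_aJ_a^{(i)}$ and $B_i=\sum\sB_aJ_a^{(i)}$.

Identities on the $\bL_r$ give identities on $\bM$. Indeed, let $T_{ab}$ be an equivariant family of operators such that $\sum T_{ab}J_a^{(1)}J_b^{(2)}$ kills every $\bL_r$. It then kills every isotypic component of $\bM\otimes V^*\otimes V^*$, so $T_{ab}=0$. The same holds for families with one index. In particular, all the $\sA_a$ and $\sB_a$ commute. Since $x_a=\sA_a-\sB_a^\dagger$ and $\partial_a=\sB_a+\sA_a^\dagger$, the relations of the Weyl algebra become
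\begin{equation}\label{eq:weyl}
[\sA_a^\dagger,\sA_b]+[\sB_b^\dagger,\sB_a]=\delta_{ab},\qquad[\sA_a,\sB_b^\dagger]=[\sA_b,\sB_a^\dagger].
\end{equation}
In the same way, \eqref{eq:cherednik} becomes
\begin{equation}\label{eq:hitchin}
[A_i^\dagger,A_j]+[B_j^\dagger,B_i]=\Omega_{ij},\qquad[A_i,B_j^\dagger]=[A_j,B_i^\dagger].
\end{equation}

\subsection{Generation by the minuscule component}

\begin{proposition}\label{prop:generation}
As a $\C[\sA,\sB]$-module, $\bM$ is generated by its $\Lambda^mV$-isotypic component.
\end{proposition}

\begin{proof}
Let $\bM'$ be the orthogonal complement of the submodule generated by this component. It is stable under the $\sA_a^\dagger$ and $\sB_a^\dagger$. Suppose that $\bM'\ne0$, and choose $V_\nu\subset\bM'$ with $\nu$ minimal in the dominance order. The only fundamental representation with the right central character is $\Lambda^mV$. Hence $\nu=\nu_1+\nu_2$ with $\nu_1$ and $\nu_2$ dominant and non-zero.

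Embed $V_{\nu_k}$ in $V^{\otimes r_k}$, with $r=r_1+r_2>n$, and consider
\[W=\Hom_{SL_n}(V_{\nu_1}\otimes V_{\nu_2},\bM')\subset\bL_r.\]
Put $\mathbf A=\sum_{i\le r_1}A_i$ and $\mathbf B=\sum_{i\le r_1}B_i$. Then $W$ is stable under $\mathbf A^\dagger$ and $\mathbf B^\dagger$. If $\Pi$ is the orthogonal projection onto $W$, it follows that
\[\tr\Pi[\mathbf A^\dagger,\mathbf A]=\|\mathbf A\Pi\|^2-\|\Pi\mathbf A\Pi\|^2\ge0,\]
and similarly for $\mathbf B$. On the other hand, \eqref{eq:hitchin} gives
\[[\mathbf A^\dagger,\mathbf A]+[\mathbf B^\dagger,\mathbf B]=-\sum_{i\le r_1<j}\Omega_{ij}.\]
By minimality of $\nu$, every element of $W$ factors through the top summand $V_\nu$ of $V_{\nu_1}\otimes V_{\nu_2}$. On that summand $\sum_aJ_a\otimes J_a$ is the scalar $(\nu_1,\nu_2)>0$. So the right-hand side is a negative scalar on $W\ne0$, which is a contradiction.
\end{proof}

\subsection{Comparison with the Hodge filtration}

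\begin{proposition}\label{prop:hodge}
The $\C[\sA,\sB]$-module $\bM$ is isomorphic to $\gr\bM$, compatibly with the action of $SL_n$.
\end{proposition}

\begin{proof}
We first construct a filtration. Fix $u\in\C$ of absolute value one and infinite order. By \eqref{eq:hitchin}, the operators $A_i-\bar uB_i^\dagger$ and $uB_i+A_i^\dagger$ satisfy \eqref{eq:cherednik}. The module they define has the dimension of the unique finite-dimensional simple module, so it is isomorphic to $\bL_r$. Our metric has the property of Lemma~\ref{lem:harmonic} for this module too, with commuting operators $A_i$ and $uB_i$. So there is a unitary $\Sf_r$-automorphism $g_r$ of $\bL_r$, unique up to scalars, that conjugates $(A_i,B_i)$ to $(A_i,uB_i)$.

After scaling, the $g_r$ are compatible. They define a unitary $SL_n$-automorphism $g$ of $\bM$ that conjugates $(\sA_a,\sB_a)$ to $(\sA_a,u\sB_a)$. As $\bM$ is a simple $D$-module, the eigenvalues of $g$ lie in one coset of $u^\Z$. This gives an orthogonal grading $\bM=\bigoplus\bM_k$ in which $\sA_a$ has degree $0$ and $\sB_a$ has degree $1$. Put $\Fil_k=\bigoplus_{k'\le k}\bM_{k'}$. Then $x_a$ and $\partial_a$ act on the associated graded by $\sA_a$ and $\sB_a$. By Proposition~\ref{prop:generation}, $\Fil$ is a good filtration. In particular, the $\C[\sA,\sB]$-module $\bM$ is supported on $C$ with multiplicity one.

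We next show that this module is torsion-free on $C$, by an algebraic form of Verbitsky's vanishing theorem \cite{Ver}. Let $\zeta_\gamma$ run through the $\sA_a$ and $\sB_a$. Put $\zeta'_\gamma=-\sB_a$ if $\zeta_\gamma=\sA_a$, and $\zeta'_\gamma=\sA_a$ if $\zeta_\gamma=\sB_a$. Let $\epsilon_\gamma$ and $\iota_\gamma$ be exterior and interior multiplication on $\Lambda^\bullet(\gf\oplus\gf)$. On $\bM\otimes\Lambda^\bullet(\gf\oplus\gf)$ we have the Koszul differential $d=\sum\zeta_\gamma\iota_\gamma$ and the operator $d'=\sum\zeta'_\gamma\epsilon_\gamma$. Expanding the anticommutators gives
\[\{d,d^\dagger\}-\{d',d'^\dagger\}=-\sum_\gamma[\zeta_\gamma^\dagger,\zeta_\gamma]+\sum_{\gamma,\delta}\bigl([\zeta_\gamma^\dagger,\zeta_\delta]+[\zeta_\delta'^\dagger,\zeta'_\gamma]\bigr)\epsilon_\gamma\iota_\delta.\]
By \eqref{eq:weyl}, this is the scalar $k-\dim\gf$ on $\bM\otimes\Lambda^k$. Since the isotypic components are finite-dimensional, the Koszul homology vanishes for $k>\dim\gf$. So $\bM$ has depth at least $\dim\gf=\dim C$ at the origin. Every closed $SL_n$-stable subvariety of $C$ contains the origin, so the generic point of $C$ is the only associated prime.

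Finally, let $\Fil^H$ be the Hodge filtration, and let $c$ be the least integer with $\Fil_k\subset\Fil^H_{k+c}$ for all $k$. The induced map of associated graded modules is non-zero. Both are torsion-free of rank one on $C$, so the map is injective. This forces $\Fil_k=\Fil^H_{k+c}$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generators}]
Let $\mathfrak a$ be the ideal of the origin. By \eqref{eq:mult} and Propositions~\ref{prop:generation} and~\ref{prop:hodge}, it remains to show that $\mathfrak a\gr\bM$ contains no copy of $\Lambda^mV$. By the same propositions, an equivariant map $\Lambda^mV\to\mathfrak a\gr\bM$ is a sum of composites $\xi\circ f$. Here $\xi:\Lambda^mV\to\gr\bM$ is equivariant, and $f:\gf\times\gf\to\End(\Lambda^mV)$ is an equivariant polynomial map with $f(0)=0$. As $\gr\bM$ is torsion-free, we need only show that $\xi\circ f$ vanishes at a general point $c=(N,X)$ of $C$.

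At such a point $N$ is regular, and the stabiliser of $c$ has Lie algebra spanned by $N,\dots,N^{n-1}$. This Lie algebra acts trivially on the fibre of $\gr\bM$, which is a line. So $\xi(c)$ factors through the coinvariants of $\Lambda^mV$. These are one-dimensional, because alternating polynomials in $m$ variables form a cyclic module over the ring generated by the power sums. The endomorphism $f(c)$ commutes with the stabiliser. It is nilpotent, since the orbit of $c$ has $0$ in its closure. It therefore acts by zero on the coinvariants.
\end{proof}

\section{The coherent sheaf attached to a division algebra}\label{sec:cllc}

In this section coefficients are extended to $\bar E$. Consider the restriction of scalars of $GL_n$ from the unramified extension of $\Q_p$ with residue field $\F_q$. Its affine Hecke category is that of a product of copies of $GL_n$, and we place all sheaves in the first factor.

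We write $\Delta_w$, $\nabla_w$ and $\mathrm{IC}_w$ for the standard, costandard and simple sheaves, $\mathcal J_\nu$ for the Wakimoto sheaves, and $\mathcal Z_m$ for the central sheaf attached to $\Lambda^mV$. Convolution attaches an invertible object to each element of the extended affine braid group, with $T_w\mapsto\nabla_w$ and the Bernstein element $\mathsf t_\nu\mapsto\mathcal J_\nu$. Let $\tau$ be the element of length zero in the component of $\mathcal Z_m$. Let $\Hc$ be the Iwahori--Hecke algebra.

\begin{theorem}[Zhu \cite{Zhu25}]\label{thm:zhu}
There is a functor $\Ch$ from the affine Hecke category to sheaves on the stack of isocrystals. The category generated by its image has a fully faithful functor $\mathbb L$ to complexes of coherent sheaves on $[\Mc/GL_n]$. These functors have the following properties.
\begin{enumerate}
\item Conjugate braids have isomorphic images under $\Ch$.
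\item We have $\mathbb L\Ch(\mathcal J_\nu)=\Spr(\nu)$ and $\mathbb L\Ch(\mathcal Z_m)=\Lambda^mV\otimes\Spr$. Moreover $R\End(\Spr)=\Hc$, and $Z$ is its centre.
\item For a simple reflection $s$, the complex $\mathbb L\Ch(\mathcal G\star\mathrm{IC}_s\star\mathcal G')$ vanishes where $N$ is regular.
\item The sheaf $\Ch(\mathrm{IC}_\tau)$ is the compact induction from $\Oc_D^\times$ to $D^\times$ of the trivial representation, placed on the basic stratum. Here $D$ has invariant $m/n$. Its image $\Dc$ under $\mathbb L$ is a maximal Cohen--Macaulay sheaf.
\end{enumerate}
\end{theorem}

The functor $\mathbb L$ is the categorical trace of Bezrukavnikov's equivalence, and (3) is the corresponding property of that equivalence \cite{Bez}. We normalise invariants so that (4) holds as stated.

\begin{proposition}\label{prop:D}
The sheaf $\Dc$ is isomorphic to $\Oc_{\Xc_E}(\lambda_m)$.
\end{proposition}

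\begin{proof}
We first write $\tau$, up to conjugacy, in two ways; the argument is the familiar one for torus knots (compare \cite{GL}). The braid group is the fundamental group of the space of $n$ distinct unordered points of $\C/\Z$. The element $\mathsf t_\nu$ moves points of distinct heights $c_1,\dots,c_n$, in monotone order, horizontally by the entries of $\nu$. The element $\tau$ is freely homotopic to the translation of $\frac1n\Z/\Z$ by $m/n$.

Put $r_0=0$, $r_n=m$ and $c_{n+1}=c_1$. For $0<k<n$, choose $r_k$ strictly between $\lfloor km/n\rfloor$ and $\lceil km/n\rceil$. Consider the loop in which the $k$th point first moves at height $c_k$ from real part $r_{k-1}$ to real part $r_k$, and then moves vertically to height $c_{k+1}$. There are no collisions: during the vertical motion the first $n-1$ points have distinct heights, and only the last has integral real part. So all these loops are freely homotopic.

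For $r_k=km/n$ the real parts are always distinct modulo $\Z$, and shrinking the heights gives $\tau$. Now let the $r_k$ approach the ceilings, or the floors. The horizontal motion becomes $\mathsf t_\lambda$, or $\mathsf t_{\lambda-\theta}$. In the vertical motion the last point passes all the others on one side, which contributes a product of the $n-1$ finite simple generators, all with the same exponent. Let $\rho$ be half the sum of the positive coroots. The length homomorphism sends $\tau$ to $0$ and $\mathsf t_\nu$ to $\langle2\rho,\nu\rangle$, and $\langle2\rho,\lambda\rangle=n-1=-\langle2\rho,\lambda-\theta\rangle$. So the exponent is $-1$ in the first case and $+1$ in the second.

For each simple $s$ there are maps $\mathbf 1\to\Delta_s$ and $\nabla_s\to\mathbf 1$ whose cones are shifts of $\mathrm{IC}_s$. By Theorem~\ref{thm:zhu}(1)--(3) we obtain maps
\[\Spr(\lambda)\to\Dc\to\Spr(\lambda-\theta)\]
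that are isomorphisms where $N$ is regular.

The ring $\End(\Dc)=\bar E[D^\times/\Oc_D^\times]$ has dimension one. A component of $\Mc$ with $k$ Jordan blocks has $k$-dimensional image in $\Spec Z$. So the maximal Cohen--Macaulay sheaf $\Dc$ is supported on $\Xc_E$, where it is torsion-free of rank one. By equivariance, the induced map $A(\lambda)\to A(\lambda-\theta)$ is $y^\theta$ times an element of $\hat Z$. That element is a unit, since the map is an isomorphism where $N$ is regular. Now apply Lemma~\ref{lem:sandwich}.
\end{proof}

Put $\bX=\Lambda^mV\otimes\Spr$. Over $\hat Z$ it is the direct sum of the $A_{I(w)}(\nu)$, for $w\in\Sf_n$ and $\nu$ a weight of $\Lambda^mV$.

\begin{corollary}\label{cor:psi}
There is a map $\psi:\bX\to\Dc$ that, over $\hat Z$, is the projection onto $A(\lambda)$ followed by reduction modulo $\zf$. If $\mathcal T$ is an exact functor to complexes of vector spaces and $\mathcal T(\bX)$ is concentrated in degree zero, then $H^0\mathcal T(\psi)$ is surjective.
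\end{corollary}

\begin{proof}
Over $\hat Z$, the sheaf $\Oc_{\Xc_E}=A/\zf$ has a resolution by the $A_I$, the tensor product over $i$ of the complexes $A/y_i\xrightarrow{z_i}A$. It follows that $\pi=R\Hom(\Spr,\Oc_{\Xc_E})$ is the cyclic $\Hc$-module $Z/\zf$ in degree zero. It also follows that $\pi\otimes^L_\Hc\Spr\to\Oc_{\Xc_E}$ is an isomorphism; both sides are supported on $\zf=0$, so this can be checked over $\hat Z$.

Since $\Hc$ has finite global dimension, $\Oc_{\Xc_E}$ has a finite resolution by summands of sums of $\Spr$, whose degree zero term is $\Spr$. Tensor this with $\Lambda^mV$. The eigenlines of $\Phi$ split $\Lambda^mV\otimes\Oc_{\Xc_E}$ as $\bigoplus_\nu\Oc(\nu)$, and $\Dc$ is the summand $\nu=\lambda$.
\end{proof}

\section{The patched module}\label{sec:patching}

We return to the global setting and impose Assumption~\ref{ass}. From now on $\Xc$, $\Mc$, $Z$, $\Hc$, $\bX$, $\Dc$ and $\psi$ denote products over $v\in S$. Put $\Lambda=\bigotimes_v\Lambda^{m_v}V$ and $d=\sum_vm_v(n-m_v)$. The algebra $\Ec=\End(\bX\oplus\Dc)$ is finite over $Z$. After enlarging $E$, we may therefore assume that it, and its description in Section~\ref{sec:cllc}, are defined over $E$.

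\subsection{An auxiliary Shimura variety}
Let $G_0$ be the unitary group of a Hermitian space over $F$ that has signature $(m_v,n-m_v)$ at $\tau_v$ for $v\in S$, is definite at the other infinite places, and is quasi-split at all finite places. The parity condition for the existence of $G_0$ is the same as that for $G$, and $G$ is the inner form attached to the basic locus at $p$. We give $G_0$ Iwahori level at $S$ and the level $U$ elsewhere.

The resulting Shimura variety is compact of dimension $d$. Since $[F(\zeta_l):F]>n$, all stabilisers have order prime to $l$, and we may treat it as an orbifold. Its product with a finite set coming from a torus is of PEL type \cite{RSZ}. Prime-to-$p$ Hecke operators permute that set transitively, so results for Hodge type apply on taking invariants.

Let $Q$ be a set of Taylor--Wiles places, possibly empty, with group of diamond operators $\Delta_Q$, as in \cite[Section 3.5]{CHT}. Let $H_Q$ and $M_Q$ be the $\Oc$-duals of the middle cohomology of the Shimura variety and of the automorphic forms on $G$, at level $Q$, localised at $\mf$ and at the chosen eigenvalues at $Q$. We use the following known results.

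\begin{enumerate}
\item[(a)] The cohomology localised at $\mf$ is concentrated in degree $d$, with $\Oc$- or $\F$-coefficients \cite{CS,YZ}. Hence $H_Q$, like $M_Q$, is free over $\Oc[\Delta_Q]$.
\item[(b)] The automorphic representations $\pi$ of $G_0$ that contribute have cuspidal base change and multiplicity one, and every cuspidal conjugate self-dual representation of this weight and level descends to $G_0$ \cite{Lab}. The components $\pi_v$, for $v\in S$, are generic. The action of $G_{F'}$ on the $\pi$-part is $\bigotimes_v\Lambda^{m_v}\rho_\pi^{\tau_v}$, up to a cyclotomic twist \cite{KSZ,SS}.
\item[(c)] There is an Igusa sheaf $\mathfrak I$ on the stack of isocrystals, with an action of the Hecke operators away from $p$. At Iwahori level at $p$, $R\Hom(\Ch(\boxtimes_v\mathcal Z_{m_v}),\mathfrak I)$ is the cohomology of the Shimura variety, shifted by $d$ and Tate twisted. This is equivariant for the Iwahori--Hecke algebra and for the local Weil group, which acts on the left through $\Lambda$. The $!$-restriction of $\mathfrak I$ to the basic stratum is the space of functions on the basic Igusa variety \cite[Section 1.2]{YZ}. By uniformisation \cite{RZ}, this is the space of automorphic forms on $G$.
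\end{enumerate}

We normalise $\rho_\pi$, dualising and twisting if necessary, so that the centre $Z$ of $\Hc$ acts on the $\pi$-part of $H_Q$ through the characteristic polynomials of Frobenius in $\rho_\pi$.

\begin{proposition}\label{prop:action}
The algebra $\Ec$ acts on $(H_Q\oplus M_Q)[1/l]$, commuting with the Hecke operators away from $p$. On $H_Q[1/l]$, $Z$ acts as the centre of $\Hc$ and $N$ acts as the monodromy. The map $\psi:H_Q[1/l]\to M_Q[1/l]$ is surjective. Each element of $\Ec$ has a multiple by a power of $l$, independent of $Q$, that preserves $H_Q\oplus M_Q$.
\end{proposition}

\begin{proof}
Apply the dual of $R\Hom(-,\mathfrak I)$ and localise. At places above $p$ outside $S$, we start at Iwahori level and apply the idempotent of the hyperspecial subgroup. This commutes with $\Ec$, and its denominator is independent of $Q$. The first two statements now follow from (c), and the third from (a) and Corollary~\ref{cor:psi}.

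For the last statement, recall that a morphism $\Ch(\mathcal G)\to\Ch(\mathcal G')$ is, by adjunction, a cohomological correspondence on a bounded stack of local shtukas. It acts through its pullback to the special fibre of the Shimura variety, along the Cartesian square that defines the Igusa stack \cite[Section 6]{Zhu25}. The central sheaves and $\mathrm{IC}_\tau$ are constructible sheaves defined over $\Z_l$. So a multiple of the correspondence is defined over $\Oc$. This multiple is chosen locally, without reference to the level away from $p$.
\end{proof}

In particular, the Hecke algebra acting on $M_Q$ is a quotient of the one acting on $H_Q$.

\subsection{Patching}
We take the polarised deformation problem that is Fontaine--Laffaille at $l$, has unipotent inertia at $S$, and is unramified elsewhere. We patch $H_Q\oplus M_Q$ as in \cite[Section 3.5]{CHT} and \cite{LTXZZ}, using ultrafilters \cite{Sch,Man21} so that the construction is functorial.

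We obtain a power series ring $S_\infty$ over $\Oc$ and an $S_\infty$-algebra $R_\infty$ of the same dimension. The latter is a power series ring over the completed tensor product of the reduced, flat, unipotent lifting rings at $S$. We also obtain $R_\infty$-modules $H_\infty$ and $M_\infty$ that are finite free over $S_\infty$ and specialise to $H_\emptyset$ and $M_\emptyset$.

The morphism $\Spec R_\infty[1/l]\to\Mc$ is regular. The ideal $\zf$ cuts out $\Sc=\Spec R^{\mathrm{St}}_\infty[1/l]$, to which Lemma~\ref{lem:pic} applies. By the last statement of Proposition~\ref{prop:action}, $\Ec$ acts $R_\infty$-linearly on $(H_\infty\oplus M_\infty)[1/l]$, with $Z$ acting through $R_\infty[1/l]$. As $\zf$ kills $\Dc$, the module $M_\infty$ is a non-zero maximal Cohen--Macaulay $R_\infty^{\mathrm{St}}$-module.

Let $e\in\Hc$ be the idempotent of the sign character of the finite Hecke algebra. Let $h\mapsto h^*$ be the anti-involution of $\Hc$ induced by $g\mapsto w_0g^Tw_0$. By the theorem of Gelfand and Kazhdan, it fixes $Z$ and the class of every simple module.

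\begin{proposition}\label{prop:P}\leavevmode
\begin{enumerate}
\item We have $H_\infty\cong\Lambda\otimes P$ for a maximal Cohen--Macaulay $R_\infty$-module $P$. After inverting $l$, $N$ acts through the first factor and $\Hc$ through the second.
\item The module $eP[1/l]$ has generic rank one on every component of $\Spec R_\infty[1/l]$, and $P[1/l]$ has generic rank one on $\Sc$.
\item There is a perfect pairing $H_\infty\times H_\infty\to S_\infty$ for which $R_\infty$ is self-adjoint and $h\in\Hc$ has adjoint $h^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By (b) and Assumption~\ref{ass}(3), $H_Q$ is typic for the tensor product of exterior powers of the Hecke-valued Galois representation \cite[Section 5]{Sch}. The framings identify the action of inertia on that representation with the universal one. We patch the resulting decompositions.

(2) By \cite[Theorem 4.4.1]{BLGGT} and (b), each component contains a classical point of level $Q=\emptyset$. The $\pi_v$ are generic, so this is a regular point \cite[Lemma 1.3.2]{BLGGT}, and $P$ is locally free there. By multiplicity one, its fibre is dual to the Iwahori invariants of $\bigotimes_{v\in S}\pi_v$. For generic $\pi_v$ the image of $e$ is a line, and for Steinberg $\pi_v$ the whole space is a line.

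(3) Conjugating matrix entries in an orthogonal basis gives an automorphism $\vartheta$ of $G_0$ over $F^+$. It acts on the symmetric space. At split places it is the inverse transpose, up to conjugacy. At inert places it takes the lattice defining the level to an isometric one. So, after an inner twist by $G_0(\mathbb A^\infty_{F^+})$, it preserves the level, and we may take $g\mapsto\vartheta(g)^{-1}$ to be:
\begin{itemize}
\item $g\mapsto w_0g^Tw_0$ at $S$;
\item $g\mapsto\delta g^T\delta^{-1}$ at $u\in Q$, where $\delta=\mathrm{diag}(1,\dots,1,\varpi_u)$;
\item transposition at the other split places.
\end{itemize}
Twist the Poincar\'e pairing by $\vartheta$. The spherical operators, the operators at $Q$ and the diamond operators become self-adjoint, and $h$ has adjoint $h^*$. We obtain perfect $\Oc[\Delta_Q]$-valued pairings on the $H_Q$, and these patch as in \cite{Man21}.
\end{proof}

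\subsection{Level raising}
Let $\eta$ be a generic point of the pullback of $\Yc_i$ to $\Sc$. By Lemma~\ref{lem:nodes}, the completed local ring of $R_\infty[1/l]$ at $\eta$ is $O=k[[y,z]]/(yz)$, where $y=y_i$, $z=z_i$ and $k$ is a field. The branch $z=0$ lies on $\Sc$. A subscript $\eta$ denotes completion at $\eta$.

\begin{lemma}\label{lem:raising}
We have $P_\eta\cong O\oplus(O/y)^c$ for some $c$. In particular, the elements of $H_{\infty,\eta}$ killed by $z$ are exactly the multiples of $y$.
\end{lemma}

\begin{proof}
The indecomposable maximal Cohen--Macaulay $O$-modules are $O$, $O/y$ and $O/z$. Since $P$ has rank one on $\Sc$, the only other possibility is $P_\eta=P'\oplus P''$, with $P'\cong O/z$ and $P''$ free over $O/y=k[[z]]$. Suppose that this holds. The decomposition is canonical, so it is $\Hc$-stable. By Proposition~\ref{prop:P}(3), $\Lambda\otimes P''$ has a perfect $k[[z]]$-valued pairing for which $h$ has adjoint $h^*$.

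Complete $\Hc$ at the prime of $Z$ below $\eta$. It becomes the endomorphism ring of $\bigoplus A_{I(w)}$, and the projections onto the summands are primitive idempotents. The idempotent $e$ is primitive, because $e\Hc e=Z$. It is therefore conjugate to the projection $\epsilon$ onto some $A_I$. Let $\epsilon'$ be the projection onto a summand $A_J$, where $J$ differs from $I$ in the element $i$ alone. By Lemma~\ref{lem:nodes}, $\epsilon'\Hc\epsilon$ and $\epsilon\Hc\epsilon'$ have generators $f$ and $f'$ over the centre, with $f'f=z\epsilon$ and $ff'=z\epsilon'$.

By Proposition~\ref{prop:P}(2), $\epsilon P''$ has rank one, and hence so does $\epsilon'P''$. So one of the maps $f$ and $f'$ between them is an isomorphism and the other is not. On the other hand, $*$ fixes every simple module. After composing it with an inner automorphism, and changing the pairing accordingly, we may assume that it fixes $\epsilon$ and $\epsilon'$. Then $f^*$ is a unit times $f'$. So $f$ and $f'$ have cokernels of the same length on $\Lambda\otimes P''$, which is a contradiction.
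\end{proof}

Let $\bar H$ be the reflexive hull of $H_\infty[1/l]/\zf$ on the regular scheme $\Sc$. Then $\bar H=\Lambda\otimes\mathcal L$ for a line bundle $\mathcal L$.

\begin{lemma}\label{lem:trivial}
The line bundle $\mathcal L$ is trivial.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:P}, $H_\infty$ is a faithful $R_\infty$-module, so $R_\infty$ is finite over $S_\infty$. The pairing identifies the $\zf$-torsion in $H_\infty[1/l]$ with $\bar H^\vee\otimes\omega_\Sc$. The natural map from this torsion to $\bar H$ is an isomorphism away from $\Yc$, where $\Sc$ is open in $\Spec R_\infty[1/l]$. By Lemma~\ref{lem:raising}, its image is $\bar H(-\Yc)$.

Since $\omega_\Sc\cong\Oc(-\Yc)$ by \eqref{eq:divisors}, we get $\bar H\cong\bar H^\vee$. Taking determinants shows that $\mathcal L^{2\dim\Lambda}$ is trivial. As $l>n$, the integer $2\dim\Lambda$ is prime to $l$, and Lemma~\ref{lem:pic}(2) applies.
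\end{proof}

\subsection{Proof of Theorem~\ref{thm:patched}}
The bundle $\bar H=\Lambda\otimes\Oc_\Sc$ has two decompositions. One comes from the eigenlines of $\Phi$. The other comes from the action of $\Ec\otimes_Z\hat Z$ and the decomposition of $\bX$. We do not know that they agree, and we compare them using only the monodromy.

Let $\mu$ and $\mu'$ be the highest and lowest weights of $\Lambda$, and write $\mu-\mu'=\sum d_i\alpha_i$. Then $d_i\ge1$ and $\sum d_i=d$. In terms of the eigenlines, $N^d$ is a non-zero constant times $y^{\mu-\mu'}:\Oc(\mu)\to\Oc(\mu')$. So $\bar H/\ker N^d\cong\Oc(\mu)$, and the entries of $N^d$ vanish exactly on $\sum d_i\Yc_i$.

For a weight $\nu$ of $\Lambda$, let $\bar H_\nu\subset\bar H$ be the image of the projector onto the summand $A(\nu)$ of $\bX$. The elements $y_i:A(\nu+\alpha_i)\to A(\nu)$ of $\Ec\otimes_Z\hat Z$ induce maps
\[\tilde y_i:\bar H_{\nu+\alpha_i}\to\bar H_\nu.\]
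As an endomorphism of $\bX$, $N^d$ kills the summands with $I(w)\ne\emptyset$, since every $d_i\ge1$. On $\bar H$ it is therefore a non-zero constant times the composite of the $\tilde y_i$ along any maximal chain of weights from $\mu$ to $\mu'$. Every weight lies on such a chain, so every $\bar H_\nu$ is non-zero. Counting ranks, the $\bar H_\nu$ are line bundles with direct sum $\bar H$, and $\bar H_\mu\cong\Oc(\mu)$.

We have $z_iy_i=0$ in $\Ec\otimes_Z\hat Z$. By Lemma~\ref{lem:raising}, each $\tilde y_i$ therefore vanishes along $\Yc_i$. A maximal chain has $d_i$ steps of type $i$, and the composite has divisor $\sum d_i\Yc_i$. So each $\tilde y_i$ has divisor exactly $\Yc_i$. By \eqref{eq:divisors},
\[\bar H_\nu\cong\Oc(\nu)\quad\text{for every weight }\nu\text{ of }\Lambda.\]

The module $M_\infty[1/l]$ is a non-zero vector bundle on $\Sc$, and $\psi$ induces a map $\bar H_\lambda\to M_\infty[1/l]$. A classical point in the support of $M_\emptyset$ is a regular point of $R_\infty[1/l]$, so it lies off $\Yc$. There the map is surjective, by Proposition~\ref{prop:action}. Hence $M_\infty[1/l]$ is a line bundle.

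Finally, by Proposition~\ref{prop:D} there is an element $\psi'=y^\theta:\Dc\to A(\lambda-\theta)$ of $\Ec\otimes_Z\hat Z$, with $\psi'\psi=y^\theta$. It induces a map $M_\infty[1/l]\to\bar H_{\lambda-\theta}$. This comes from elements killed by $\zf$, so it vanishes along $\Yc$ by Lemma~\ref{lem:raising}. The composite
\[\bar H_\lambda\xrightarrow{\ \psi\ }M_\infty[1/l]\xrightarrow{\ \psi'\ }\bar H_{\lambda-\theta}\]
is a composite of the maps $\tilde y_i$, one for each $i$, and so has divisor exactly $\Yc$. Thus $\psi$ vanishes nowhere, and $M_\infty[1/l]\cong\Oc(\lambda)$. The theorem now follows from Lemma~\ref{lem:pic}(1).\qed

\end{document}
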